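# Instability of Fermi Surfaces at Every Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Fermi sea is shown to be unstable against finite range interactions of fixed shape and arbitrarily small strength. The systems are stacks of metallic layers that exchange no single particles. Half filled chains with nearest neighbour repulsion in four or more dimensions form a charge density wave at positive temperature, for every value of the coupling. For alternating electron and hole layers with any Fermi surface, pair tunneling of any strength either makes the stack superconducting or removes the jump in the occupation number. With a summable long range coupling between layers, both results hold in three dimensions.

## Table of Contents

- §I Introduction
- §II Stacks and their Equilibrium States
- §III The Infrared Bound
- §IV Equal Time Correlations
- §V The Cooper Instability
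- §VI Lee–Yang Measures
- §VII The Peierls Instability
- Appendix A: Order Along the Chains
- References
- Notation

## I. Introduction

We use reflection positivity between layers to prove two Fermi surface instabilities for all values of the coupling constant. The simplest example consists of spinless fermions on $\mathbb Z^D$, $D\ge4$, with Hamiltonian

$$H=-\sum_u\big(c_u^*c_{u+e_1}+c^*_{u+e_1}c_u\big)+V\sum_{\langle uu'\rangle}\big(c_u^*c_u-\tfrac12\big)\big(c_{u'}^*c_{u'}-\tfrac12\big).\tag{I.1}$$

At $V=0$ this is a metal with Fermi surface $k_1=\pm\pi/2$. We show that for **every** $V>0$ it has checkerboard long range order at all sufficiently low positive temperatures.

In [FKTo3], Feldman, Knörrer and Trubowitz show that the ladders are the only marginal part of the flow of the four legged vertex of a two dimensional Fermi gas. For an asymmetric Fermi curve the ladders stay bounded, and the occupation number of the interacting system has a jump [FKTf1]. For a symmetric or nested Fermi surface a ladder diverges. An attraction of any strength $\lambda$ in that channel is then expected to destroy the Fermi surface and to break a symmetry, at a temperature of order $e^{-{\rm const}/\lambda}$. See [FT].

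Convergent expansions stop short of this temperature [DR, BGM]. Existing proofs of symmetry breaking use static degrees of freedom [KL], a large number of flavours [KMR, FG], or strong coupling [MS]. As far as we know, Theorem II.6 is the first result in which a Fermi sea without static degrees of freedom orders under a fixed finite range interaction multiplied by an arbitrarily small constant. Theorem II.8 is a converse, for stacks, to the Fermi liquid theorem of [FKTf1].

The case of greatest interest, the Hubbard model with hopping in all directions, is not settled here. Our proofs require that there be no hopping between layers and that the interlayer coupling generate a transient random walk. For curved Fermi surfaces we prove that the Fermi liquid is destroyed, but we do not exclude a state with neither a Fermi surface nor order. We obtain no formula for the critical temperature.

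The argument is as follows. In the absence of order, an infrared bound in the stacking directions bounds the susceptibility of a single layer uniformly in the temperature (§III). This susceptibility dominates the bubble built from the exact propagator, which diverges if there is a Fermi surface (§§IV, V). For chains it also controls the charge fluctuations. Bounded fluctuations at half filling force a structure of period two, and the Lee–Yang property shows that no such structure exists without a density wave (§§VI, VII). The symbols used are listed after the references.

## II. Stacks and their Equilibrium States

Sites are pairs $(x,z)\in\mathbb Z^d\times\mathbb Z^r$, where $z$ labels the layer. We write $|\cdot|$ for the $\ell^1$ norm and call a layer even or odd according to the parity of $|z|$. The coupling constant $J>0$ is arbitrary.

**Definition II.1 (Interlayer couplings).** Let $p$ be one of the following probability distributions on $\mathbb Z^r$.

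a) $r\ge3$ and $p(z)=\frac1{2r}$ for $|z|=1$.

b) $r\in\{1,2\}$, $r<s<2r$, and $p(z)={\rm const}\,|z|^{-s}$ for odd $|z|$.

In all other cases $p(z)=0$. Set

$$\hat p(q)=\sum_zp(z)e^{iq\cdot z},\qquad W=\int_{[-\pi,\pi]^r}\frac{d^rq}{(2\pi)^r}\,\frac1{1-\hat p(q)}.$$

The function $1-\hat p$ is bounded below by ${\rm const}\,|q|^2$ in case (a) and by ${\rm const}\,|q|^{s-r}$ in case (b). Hence $W<\infty$.

**Definition II.2 (Density stack).** Let $t$ and $v\ge0$ be real, even, finitely supported functions on $\mathbb Z^d$ that vanish when $|x|$ is even. For spinless fermions set $\rho_{x,z}=c^*_{x,z}c_{x,z}-\frac12$ and

$$H=\sum_z\sum_{x,y}\Big[t(x-y)\,c^*_{x,z}c_{y,z}+v(x-y)\,\rho_{x,z}\rho_{y,z}\Big]+J\sum_x\sum_{z,z'}p(z-z')\,\rho_{x,z}\rho_{x,z'}.$$

The order field is $X_{x,z}=2(-1)^{|x|+|z|}\rho_{x,z}$.

**Definition II.3 (Pairing stack).** Let $h$ be any translation invariant, finite range, particle number conserving Hamiltonian for spinless fermions on $\mathbb Z^d$. It may be interacting, and it includes the chemical potential. Let $\bar h$ be obtained by conjugating its coefficients, and let $U\ge0$. Each even layer carries spin $\frac12$ fermions with Hamiltonian

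$$h(c_\uparrow)+\bar h(c_\downarrow)-U\sum_xc^*_{x\uparrow}c_{x\uparrow}c^*_{x\downarrow}c_{x\downarrow}.$$

Each odd layer carries the image of this Hamiltonian under $c_\uparrow\mapsto c_\uparrow^*$, $c_\downarrow\mapsto-c_\downarrow^*$. With $\Delta_{x,z}=c_{x,z,\downarrow}c_{x,z,\uparrow}$, the Hamiltonian $H$ is the sum of the layer Hamiltonians and

$$-J\sum_x\sum_{z,z'}p(z-z')\,\Delta^*_{x,z}\Delta_{x,z'}.$$

It conserves particle number. The order field is $X_{x,z}=\Delta_{x,z}+\Delta^*_{x,z}$.

**Definition II.4 (States and order).**

i) Put the system on the torus of even side $L$, with periodized couplings, and denote its Gibbs state by $\langle\,\cdot\,\rangle$. An *equilibrium state* at inverse temperature $\beta$ is a weak limit point of these states as $L\to\infty$.

ii) The *order parameter* $m(\omega)\ge0$ of an equilibrium state is given by

$$m(\omega)^2=\lim_{R\to\infty}R^{-2r}\,\omega\Big(\Big[\sum_{z\in\{1,\dots,R\}^r}X_{0,z}\Big]^2\Big).$$

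The limit exists because $\omega(X_{0,z}X_{0,z'})$ is a positive definite function of $z-z'$.

iii) The stack *orders* if there are $\beta_0<\infty$ and $m_0>0$ such that every equilibrium state with $\beta\ge\beta_0$ has $m(\omega)\ge m_0$.

iv) A *normal ground state* is a weak limit point of equilibrium states $\omega_i$ with $\beta_i\to\infty$ and $m(\omega_i)\to0$.

By compactness, a stack either orders or has a normal ground state. By symmetry $\omega(X_{x,z})=0$. So $m(\omega)>0$ means that the particle–hole symmetry, respectively the particle number symmetry, is spontaneously broken.

**Remark II.5.** The interactions are summable, and each term involves a bounded number of sites. Therefore the torus dynamics converge to a dynamics $\alpha_t$, equilibrium states are KMS states, and their limit points as $\beta\to\infty$ are ground states [BR, §§5.3, 6.2], [NSY]. We write $A(\tau)=\alpha_{-i\tau}(A)$.

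The functions $\omega(A(\tau)B)$, $0\le\tau<\beta$, converge in both limits. Indeed, the real time correlations converge, so the spectral measures converge weakly, and the KMS condition bounds the integral of $e^{-\beta E}$ against them.

The main results are the following.

**Theorem II.6 (Peierls instability).** *Consider a density stack with any $J>0$.*

*i) If $d=1$, the stack orders.*

*ii) For any $d$, every normal ground state obeys $\sum_x|x|\,|\omega(\rho_{x,0}\rho_{0,0})|<\infty$.*

**Corollary II.7.** *Let $D\ge4$ and $V>0$. There are $\beta_0<\infty$ and $m_0>0$ such that, for $\beta\ge\beta_0$, every limit point of the Gibbs states of* (I.1) *along $L\equiv2\bmod4$ obeys*

$$\lim_{|u|\to\infty}(-1)^{|u|}\,\omega(\rho_u\rho_0)\ge\tfrac14m_0^2.$$

The Corollary is proved in Appendix A. For the pairing stack, abbreviate $c_x=c_{x,0,\uparrow}$ and set

$$G^+(x,\tau)=\omega\big(c_x(\tau)c_0^*\big),\qquad G^-(x,\tau)=\omega\big(c^*_x(\tau)c_0\big),\qquad\gamma(x)=\omega(c_0^*c_x).$$

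The occupation number $n(\mathbf k)$ is the Fourier transform of $\gamma$.

**Theorem II.8 (Cooper instability).** *Consider a pairing stack with any $d$, $h$, $U\ge0$ and $J>0$.*

*i) Every equilibrium state with $m(\omega)=0$ obeys*

$$J\int_0^\beta d\tau\sum_x|G^+(x,\tau)|^2\le W.\tag{II.1}$$

*ii) Every normal ground state obeys $\sum_x|x|\,|\gamma(x)|^2<\infty$. In particular, $n(\mathbf k)$ does not jump across any piece of a $C^1$ hypersurface.*

*Thus either the stack is superconducting at positive temperature, or it has a ground state without a Fermi surface.*

**Remark II.9.**

i) For the free propagator with dispersion relation $e(\mathbf k)$, the left side of (II.1) is
$$J\int\frac{d^d\mathbf k}{(2\pi)^d}\,\frac{\tanh(\beta e(\mathbf k)/2)}{2e(\mathbf k)}.$$
Setting this equal to one gives the BCS equation for the critical temperature. So (II.1) is the BCS stability criterion, proved for the exact propagator, with $1$ replaced by $W$. In case (a), $W\approx1.52$ for $r=3$ and $W\to1$ as $r\to\infty$.

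ii) For a free Fermi sea, $\omega(\rho_x\rho_0)=-|\gamma(x)|^2$ for $x\ne0$, and the sums in both Theorems diverge.

iii) Case (b) gives chains in two and three dimensions, and two dimensional layers in three dimensions.

iv) Taking $t$ supported on $\{\pm1,\pm\ell\}$, with $\ell$ odd, Theorem II.6.i applies to the square lattice rolled into a helical tube of circumference $\ell$. We do not control $\beta_0$ as $\ell\to\infty$.

## III. The Infrared Bound

The first two Lemmas are standard. See [DLS, L, MN].

**Lemma III.1 (Two copies).** *Let $c_i,b_i$, $i\in I$, be finitely many fermionic annihilation operators. Let $a_i$ be the annihilation operators on the Fock space $\mathcal F$ over $I$, let $N$ be the number operator, and set $P=(-1)^N$. The Fock space of the $c_i,b_i$ can be identified with $\mathcal F\otimes\mathcal F$ so that*

$$c_i=Pa_i\otimes1,\qquad b_ic_i=a_i\otimes a_i,\qquad A(c)=A(a)\otimes1,\qquad A(b)=1\otimes A(a)$$

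*for every particle number conserving polynomial $A$.*

**Proof:** Start from $c_i=a_i\otimes1$ and $b_i=P\otimes a_i$. Conjugate by $(-1)^{N(N-1)/2}\otimes1$. This replaces $a_i$ by $Pa_i$ in the first factor and fixes all particle number conserving operators. ∎

**Lemma III.2.** *For families of matrices $\mathbf a=(A,C_\alpha,D,E)$ and $\mathbf a'=(A',C'_\alpha,D',E')$ and for $s,t\ge0$, set*

$$K=A\otimes1+1\otimes\bar A'+\sum_\alpha C_\alpha\otimes\bar C'_\alpha,\qquad\mathcal Z(\mathbf a,\mathbf a')={\rm Tr}\big[e^{sK}(D\otimes\bar D')\,e^{tK}(E\otimes\bar E')\big].$$

*Then $\mathcal Z(\mathbf a,\mathbf a)\ge0$ and $|\mathcal Z(\mathbf a,\mathbf a')|^2\le\mathcal Z(\mathbf a,\mathbf a)\,\mathcal Z(\mathbf a',\mathbf a')$.*

**Proof:** Expand both exponentials in Dyson series with respect to $\sum_\alpha C_\alpha\otimes\bar C'_\alpha$. For fixed times and indices, the trace is the trace of a word in $\mathbf a$ times the complex conjugate of the trace of the same word in $\mathbf a'$. So $\mathcal Z$ is a scalar product. ∎

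**Lemma III.3.** *After a particle–hole transformation in the odd layers, the torus Hamiltonian acts on a tensor product over the layers and has the form*

$$H=\sum_zH_z-\frac J4\sum_x\sum_{z,z'}p_L(z-z')\big(X_{x,z}X_{x,z'}+Y_{x,z}Y_{x,z'}\big).\tag{III.1}$$

*Here $p_L$ is the periodization of $p$. The operators $H_z,X_{x,z},Y_{x,z}$ are copies, on the factor $z$, of matrices that are independent of $z$ and real in a suitable orthonormal basis.*

**Proof:** All operators involved are even in each layer, so the Fock space may be treated as a tensor product.

For the density stack use $c_{x,z}\mapsto(-1)^{|x|}c^*_{x,z}$. This preserves the layer Hamiltonian and reverses $\rho$. Take $Y=0$ and the occupation number basis.

For the pairing stack undo the transformation of Definition II.3, which exchanges $\Delta$ and $\Delta^*$. The tunneling term becomes
$$-\frac J2\sum_x\sum_{z,z'}p_L(z-z')\big(\Delta_{x,z}\Delta_{x,z'}+\Delta^*_{x,z}\Delta^*_{x,z'}\big),$$
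so we take $Y=\Delta-\Delta^*$. Apply Lemma III.1 to the two spin directions of one layer. The antiunitary involution $\xi\otimes\eta\mapsto\bar\eta\otimes\bar\xi$ commutes with the layer Hamiltonian and with each $\Delta_x$. Choose an orthonormal basis of its fixed vectors. ∎

The next Proposition is Gaussian domination [FSS, DLS, FILS], used in the stacking directions only.

**Proposition III.4.** *Let $g$ be a real function on the layer and set $\hat A_q=L^{-r/2}\sum_{x,z}g(x)e^{iq\cdot z}X_{x,z}$. For each $q\ne0$ in the dual torus,*

$$\int_0^\beta d\tau\,\big\langle\hat A_q^*(\tau)\hat A_q\big\rangle\le\frac{2\|g\|_2^2}{J\,(1-\hat p(q))}.$$

**Proof:** Write the $XX$ part of (III.1) as
$$\frac J8\sum p_L(z-z')(X_{x,z}-X_{x,z'})^2-\frac J4\sum X_{x,z}^2.$$
For a real function $f(x,z)$, let $H(f)$ be obtained by replacing $X$ by $X-f$ in the first sum, and set $Z(f)={\rm Tr}\,e^{-\beta H(f)}$.

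Let $\theta$ be the reflection of the stacking torus in a pair of opposite planes that bisect bonds, and let $\mathbb T_+$ be one of the two halves. We claim that the matrix $p_L(z-\theta z')$, $z,z'\in\mathbb T_+$, is positive semidefinite. In case (a) it is diagonal and nonnegative.

In case (b), $p$ is a positive superposition of the functions $\lambda^{|z|}-(-\lambda)^{|z|}$, $0<\lambda<1$. Let $\mu=\pm\lambda$, and label the distances of $z,z'$ from one plane by $a,b\in\{0,\dots,\frac L2-1\}$. In the direction of the reflection, periodization of $\mu^{|\cdot|}$ gives

$$\frac\mu{1-\mu^L}\Big[\mu^a\mu^b+\mu^{L/2-1-a}\mu^{L/2-1-b}\Big].$$

This is ${\rm sgn}\,\mu$ times a positive semidefinite matrix. In the remaining direction, if there is one, $\mu^{|\cdot|}$ is positive definite. The claim follows.

Diagonalizing the matrix $p_L(z-\theta z')$ puts $-H(f)$ in the form of Lemma III.2, with real matrices. Hence
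$$Z(f)^2\le Z(f^+)Z(f^-),$$
where $f^\pm$ are the $\theta$–symmetric functions that agree with $f$ on the two halves.

The function $Z(f)$ depends only on the differences $f(x,z)-f(x,z')$ and tends to zero when they are large. Choose a maximizer with the fewest nearest neighbour pairs $z,z'$ for which $f(\cdot,z)\ne f(\cdot,z')$. If there were such a pair, reflection in a plane between them would give two maximizers, one of them with fewer such pairs. So $Z(f)\le Z(0)$ for all $f$.

Expanding to second order in $f$ gives
$$\int_0^\beta\langle F(\tau)F\rangle\,d\tau\le\frac2J\sum_{x,z}f\,(f-p_L*f),\qquad F=\sum_{x,z}X_{x,z}\,(f-p_L*f)(x,z).$$
Apply this to the real and imaginary parts of $g(x)e^{iq\cdot z}$ and add. ∎

Set
$$\chi(x,\tau)=\omega\big(X_{x,0}(\tau)X_{0,0}\big).$$
In Lemma V.1 and Proposition VI.2 we show that $\chi\ge0$ for both stacks. Those proofs do not use the following Proposition.

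**Proposition III.5.**

*i) An equilibrium state with $m(\omega)=0$ obeys $\int_0^\beta d\tau\sum_x\chi(x,\tau)\le2W/J$.*

*ii) A normal ground state obeys $\int_0^\infty d\tau\sum_x\chi(x,\tau)\le W/J$.*

**Proof:** We first show that, for every equilibrium state, every finite $Q\subset\mathbb Z^d$ and $0<T\le\beta$,

$$\frac1{|Q|T}\sum_{x,y\in Q}\int_0^T\!\!\int_0^Tds\,dt\ \chi(x-y,|s-t|)\le\frac{2W}J+|Q|\,T\,m(\omega)^2.\tag{III.2}$$

Set $A_z=\sum_{x\in Q}X_{x,z}$ and $\Gamma(z)=\int_0^T\!\int_0^T\omega\big(A_z(|s-t|)A_0\big)\,ds\,dt$.

On the torus, $\langle\hat A_q^*(\tau)\hat A_q\rangle$ is nonnegative. It is invariant under $\tau\mapsto\beta-\tau$, because $H$ is invariant under $z\mapsto-z$. By Proposition III.4, the Fourier transform of the torus version of $\Gamma$ therefore lies between $0$ and $2|Q|T/\big(J(1-\hat p(q))\big)$ for $q\ne0$.

Let $L\to\infty$. Then $\Gamma$ is the Fourier transform of a positive measure whose restriction to $q\ne0$ has mass at most $2|Q|TW/J$. The mass of its atom at $q=0$ is

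$$\lim_{R\to\infty}R^{-2r}\int_0^T\!\!\int_0^T\omega\big(\mathcal A_R(|s-t|)\mathcal A_R\big)\,ds\,dt,\qquad\mathcal A_R=\sum_{z\in\{1,\dots,R\}^r}A_z.$$

Since $\omega(\mathcal A_R(\tau)\mathcal A_R)\le\omega(\mathcal A_R^2)$, this is at most $T^2|Q|^2m(\omega)^2$. As $\Gamma(0)$ is the total mass, (III.2) follows.

For (i), take $T=\beta$ and let $Q$ run through large cubes. Use $\chi\ge0$ and $\chi(x,\tau)=\chi(-x,\beta-\tau)$.

For (ii), first pass to the limit in the states with $Q$ and $T$ fixed. The last term of (III.2) disappears. Then let $Q$ and $T$ grow. By Fatou's lemma, the limit inferior of the left side is at least $2\int_0^\infty d\tau\sum_x\chi(x,\tau)$. ∎

## IV. Equal Time Correlations

In this Section we trade the integral over $\tau$ for a factor $|x|$ at equal times. The energy filter is of the kind used in [HK].

**Lemma IV.1.** *There is $\varepsilon>0$ such that, for $x\ne0$ and $|t|\le\varepsilon|x|$, the commutator $[\alpha_t(X_{x,0}),X_{0,0}]$ and the anticommutator $\{\alpha_t(c_x),c_0^*\}$ have norm at most ${\rm const}\,|t|\,e^{-|x|}$.*

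**Proof:** This is the Lieb–Robinson iteration [NSY]. Its term of order $j$ is a sum over sequences of $j$ overlapping interaction terms, and is bounded by ${\rm const}\,({\rm const}\,|t|)^j/j!$. Each interaction term has diameter at most some fixed $\ell$ in the $x$ variables. So only $j\ge|x|/\ell$ contribute. ∎

**Proposition IV.2.** *Let $\omega$ be a normal ground state.*

*i) For a density stack, with $B(\tau)=\sum_x\chi(x,\tau)$,*
$$\sum_x|x|\,\chi(x,0)\le{\rm const}\Big(1+\int_0^\infty B(\tau)\,d\tau\Big).$$

*ii) For a pairing stack, with $B(\tau)=\sum_x\big(|G^+(x,\tau)|^2+|G^-(x,\tau)|^2\big)$,*
$$\sum_x|x|\,|\gamma(x)|^2\le{\rm const}\Big(1+\int_0^\infty B(\tau)\,d\tau\Big).$$

**Proof:** Fix an even, smooth function $\phi$ that is supported in $[-1,1]$ and equals one near zero. Define $w(E)$, $E\ge0$, by

$$1=w(TE)+\frac2\pi\int_0^T\phi(t/T)\,\frac{\sin tE}t\,dt,\qquad T>0.\tag{IV.1}$$

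Then $w'$ is the restriction of a Schwartz function and $w(\infty)=0$. With $\kappa(s)=se^{-s}$,

$$|w(E)|\le\frac{\rm const}{(1+E)^2}={\rm const}\int_0^\infty\kappa(s)e^{-sE}\,ds.\tag{IV.2}$$

Let $R$ run over $1,2,4,\dots$ and set $T=\varepsilon R/2$. Since $\sum_R\kappa(\tau/T)$ is bounded uniformly in $\tau$,

$$\sum_RR\int_0^\infty\kappa(s)B(sT)\,ds\le{\rm const}\int_0^\infty B(\tau)\,d\tau.\tag{IV.3}$$

So it suffices to bound the sum of $\chi(x,0)$, respectively $|\gamma(x)|^2$, over $R\le|x|<2R$ by

$${\rm const}\int_0^\infty\kappa(s)B(sT)\,ds+{\rm const}\,e^{-R/4}.\tag{IV.4}$$

i) By the spectral theorem for the energy and the layer translations, there is a positive measure $\mu$ on $[-\pi,\pi]^d\times[0,\infty)$ with
$$\chi(x,\tau)=\int e^{i\mathbf k\cdot x-\tau E}\,d\mu(\mathbf k,E)=\int e^{-\tau E}\,d\mu_x(E).$$
The measures $\mu_x$ are real because $\chi$ is real. Therefore
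$$\omega\big([\alpha_t(X_{x,0}),X_{0,0}]\big)=-2i\int\sin tE\ d\mu_x(E).$$
By (IV.1) and Lemma IV.1, for $|x|\ge R/2$,
$$\chi(x,0)=\int w(TE)\,d\mu_x(E)+O\big(Re^{-|x|}\big).$$

Choose a smooth $\psi\ge0$ that is supported in $\frac12\le|x|\le3$ and equals one on $1\le|x|\le2$. The function $\psi_R(\mathbf k)=\sum_x\psi(x/R)e^{i\mathbf k\cdot x}$ has $L^1$ norm bounded uniformly in $R$. Since $\chi\ge0$,

$$\sum_{R\le|x|<2R}\chi(x,0)\le\int|\psi_R(\mathbf k)|\,|w(TE)|\,d\mu+{\rm const}\,e^{-R/4}.$$

Again because $\chi\ge0$, the $\mathbf k$–marginal of $e^{-\tau E}d\mu$ has density at most $B(\tau)$ with respect to $d^d\mathbf k/(2\pi)^d$. Now (IV.2) gives (IV.4).

ii) Similarly,
$$G^\pm(x,\tau)=\int e^{i\mathbf k\cdot x-\tau E}\,d\mu^\pm=\int e^{-\tau E}\,d\mu_x^\pm$$
with positive measures $\mu^\pm$. Their $\mathbf k$–marginals are dominated by $d^d\mathbf k/(2\pi)^d$, by the anticommutation relations.

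The part of $\omega(\{\alpha_t(c_x),c_0^*\})$ that is odd in $t$ equals $-i\int\sin tE\ d(\mu_x^+-\mu_{-x}^-)$. For $x\ne0$, the total mass of $\mu_x^+-\mu_{-x}^-$ is $-2\gamma(x)$. By (IV.1) and Lemma IV.1, for $|x|\ge R$,
$$2|\gamma(x)|\le\Big|\int w(TE)\,d\mu_x^+\Big|+\Big|\int w(TE)\,d\mu_{-x}^-\Big|+O\big(Re^{-|x|}\big).$$

Disintegrate $\mu^\pm$ with respect to $\mathbf k$. Plancherel's theorem, (IV.2) and the Cauchy–Schwarz inequality in $s$ give

$$\sum_x\Big|\int w(TE)\,d\mu_x^\pm\Big|^2\le{\rm const}\int_0^\infty\kappa(s)\sum_x|G^\pm(x,sT)|^2\,ds.$$

This yields (IV.4). ∎

## V. The Cooper Instability

The following inequality rests on Lieb's reflection positivity in spin space [L]. It is the analogue of Weingarten's inequality in gauge theory [We].

**Lemma V.1.** *In every equilibrium state and every normal ground state of a pairing stack,*
$$|G^+(x,\tau)|^2+|G^-(x,\tau)|^2\le\chi(x,\tau).$$

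**Proof:** Work on the torus, after the transformation of Lemma III.3, which does not affect the layer $z=0$. Apply Lemma III.1 with the $c_i$ being all spin up operators and the $b_i$ all spin down operators. Then

$$-H=-\sum_zh_z\otimes1-1\otimes\sum_z\bar h_z+\sum_\alpha C_\alpha\otimes\bar C_\alpha.$$

Each $C_\alpha$ is a nonnegative multiple of an operator $a_i^*a_i$, $a_ia_j$ or $a_i^*a_j^*$. In particular $P\otimes1$ commutes with $H$, so that
$$\langle c_x(\tau)c_0^*\rangle=\big\langle(a_x\otimes1)(\tau)\,(a_0^*\otimes1)\big\rangle.$$
Lemma III.2, with $D=a_x$, $E=a_0^*$ and $D'=E'=1$, gives
$$|\langle c_x(\tau)c_0^*\rangle|^2\le\langle\Delta_{x,0}(\tau)\Delta_{0,0}^*\rangle.$$
In the same way,
$$|\langle c^*_x(\tau)c_0\rangle|^2\le\langle\Delta^*_{x,0}(\tau)\Delta_{0,0}\rangle.$$
By conservation of particle number, the sum of the two right hand sides is $\langle X_{x,0}(\tau)X_{0,0}\rangle$. Pass to the limit. ∎

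**Proof of Theorem II.8:** By the KMS condition, $G^-(x,\tau)=G^+(-x,\beta-\tau)$. So part (i) follows from Lemma V.1 and Proposition III.5.i.

The bound in part (ii) follows from Lemma V.1, Proposition III.5.ii and Proposition IV.2.ii. It implies that, for each unit vector $\mathbf e$,

$$\int_0^1\frac{dt}{t^2}\int\frac{d^d\mathbf k}{(2\pi)^d}\,\big|n(\mathbf k+t\mathbf e)-n(\mathbf k)\big|^2=\sum_x|\gamma(x)|^2\int_0^1\frac{|e^{it\mathbf e\cdot x}-1|^2}{t^2}\,dt\le{\rm const}\sum_x|x|\,|\gamma(x)|^2<\infty.$$

Suppose that $n$ had different, continuous, one sided limits along a piece of a $C^1$ hypersurface. For $\mathbf e$ transversal to it, the inner integral on the left would be at least ${\rm const}\,t$ for small $t$. The left side would then diverge. ∎

## VI. Lee–Yang Measures

**Definition VI.1.** Let $I$ be a finite set. A probability measure on $\{\pm1\}^I$ is a *Lee–Yang measure* if it is invariant under $\sigma\mapsto-\sigma$ and $F(\zeta)=\mathbb E\,e^{\zeta\cdot\sigma}$ does not vanish when ${\rm Re}\,\zeta_i>0$ for all $i$.

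By Hurwitz's theorem, marginals and limits of Lee–Yang measures are Lee–Yang measures.

We use the following case of the theorem of Lieb and Sokal [LS, §§2, 3].

> Let $\varpi$ be a signed measure on $\{\pm1\}^I$ whose Laplace transform has no zero with all ${\rm Re}\,\zeta_i>0$. If $J_{ij}\ge0$, then $e^{\sum J_{ij}\sigma_i\sigma_j}\varpi$ has the same property.

A Lee–Yang theorem for interacting fermions, covering repulsive spinless models on bipartite graphs, is due to Rayudu, Misawa, Zhao and Takahashi [RMZT]. We need fields at two different times, so we give a proof. The indefinite form in it is the one used for the sign problem in [WLITH].

**Proposition VI.2.** *In every equilibrium state and every normal ground state of a density stack, $\chi(x,\tau)\ge0$, and the joint law of any finite family of the $X_{x,z}$ is a Lee–Yang measure.*

**Proof:** It suffices to work on the torus, where we use the original fermion operators. Write $H=H_{\rm hop}+H_{\rm int}$. Let $K$ be the one particle hopping matrix, and let $\epsilon$ be multiplication by $(-1)^{|x|+|z|}$. Since $K$ is self adjoint and anticommutes with $\epsilon$, the matrix $e^{-\delta K}$ preserves the form $\langle\xi,\epsilon\xi\rangle$ for real $\delta$.

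If $\zeta$ is a function on the torus with positive real part, then multiplication by $e^{2\epsilon\zeta}$ strictly increases $\langle\xi,\epsilon\xi\rangle$ for every $\xi\ne0$. A product $M=\prod_je^{-\delta_jK}e^{2\epsilon\zeta_j}$ therefore cannot have the eigenvalue $-1$. Hence

$${\rm Tr}\prod_je^{-\delta_jH_{\rm hop}}e^{\zeta_j\cdot X}=e^{-\sum_j\sum_u\epsilon(u)\zeta_j(u)}\,\det(1+M)\ne0.$$

The left side is the Laplace transform of a signed measure on the eigenvalues of the $X$'s at all steps $j$.

The interaction couples only sites of opposite parity and is repulsive. So $-H_{\rm int}$ is a combination of products $X_uX_{u'}$ with nonnegative coefficients. By the theorem of Lieb and Sokal, the trace remains nonzero when a factor $e^{-\delta_jH_{\rm int}}$ is inserted at each step.

Let all but two of the fields $\zeta_j$ tend to zero and take the Trotter limit. The limit is positive at zero field. By Hurwitz's theorem,

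$${\rm Tr}\big[e^{-(\beta-\tau)H}e^{\zeta\cdot X}e^{-\tau H}e^{\zeta'\cdot X}\big]\ne0\qquad\text{when all }{\rm Re}\,\zeta_u>0,\ {\rm Re}\,\zeta'_u>0.$$

The same holds when some of the variables are set to zero. The symmetry $c_{x,z}\mapsto(-1)^{|x|}c^*_{x,z}$ reverses all $X_{x,z}$. So setting $\zeta'=0$ gives the second claim.

For the first claim, keep one variable $\zeta$ and one variable $\zeta'$. The normalized trace is then
$$\cosh\zeta\,\cosh\zeta'\,\big(1+\langle X_{x,0}(\tau)X_{0,0}\rangle\tanh\zeta\tanh\zeta'\big).$$
The product $\tanh\zeta\tanh\zeta'$ takes every value outside $(-\infty,0]$. Hence $\langle X_{x,0}(\tau)X_{0,0}\rangle\ge0$. ∎

**Proposition VI.3.** *Let $I$ be the disjoint union of $A$ and $A'$. If a Lee–Yang measure obeys $\mathbb E\,\sigma_i\sigma_j=0$ for all $i\in A$, $j\in A'$, then $(\sigma_i)_{i\in A}$ and $(\sigma_j)_{j\in A'}$ are independent.*

**Proof:** Write $\zeta=(\xi,\eta)\in\mathbb C^A\times\mathbb C^{A'}$. Near the origin set $\Phi=\log F$ and $M_i=\partial_i\Phi$.

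We have $F=ae^{\zeta_i}+be^{-\zeta_i}$, where $a$ and $b$ depend only on the other variables and $a\ne0$ when these are small. If they also have positive real part, the Lee–Yang property forces $|b|\le|a|$. Consequently ${\rm Re}\,M_i\ge0$ for small $\zeta$ with ${\rm Re}\,\zeta\ge0$. Since the measure is even, $M_i$ is purely imaginary when $\zeta$ is.

We claim:

> (∗) Let $i\in A$ and let $\xi$ be small and purely imaginary. If $\partial_jM_i(\xi,0)=0$ for all $j\in A'$, then $M_i(\xi,\eta)$ is independent of $\eta$.

To see this, fix $\eta_0\in(0,\infty)^{A'}$. The function $s\mapsto M_i(\xi,s\eta_0)-M_i(\xi,0)$ is analytic near zero and has nonnegative real part for ${\rm Re}\,s>0$. It vanishes at least to second order at $s=0$. A nonzero function with such a zero takes values with negative real part in every small right half disc. So the function vanishes identically. As $\eta_0$ is arbitrary, (∗) follows by analyticity.

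By hypothesis $\partial_i\partial_j\Phi(0,0)=0$ for $i\in A$, $j\in A'$. Apply (∗) at the origin with the roles of $A$ and $A'$ exchanged. It shows that $M_j(\xi,0)$ is independent of $\xi$. Hence $\partial_i\partial_j\Phi(\xi,0)=0$ for all small $\xi$.

Now (∗) applies to every small imaginary $\xi$. By analyticity, $\partial_i\partial_j\Phi$ vanishes identically. Therefore $F(\xi,\eta)=F(\xi,0)F(0,\eta)$. ∎

## VII. The Peierls Instability

**Proof of Theorem II.6:** Let $\omega$ be a normal ground state of a density stack. By Propositions VI.2 and III.5.ii, $B(\tau)=\sum_x\chi(x,\tau)$ is integrable on $(0,\infty)$. Set
$$C(x)=\omega(\rho_{x,0}\rho_{0,0})=\tfrac14(-1)^{|x|}\chi(x,0).$$
By Proposition IV.2.i,

$$\sum_x|x|\,|C(x)|<\infty.\tag{VII.1}$$

This is part (ii).

For part (i), let $d=1$. We show that (VII.1) leads to a contradiction, so that no normal ground state exists. The commuting operators $\rho_x=\rho_{x,0}$ form, under $\omega$, a stationary process with values $\pm\frac12$ and mean zero. Denote the shift by $S$ and set $N_\ell=\rho_1+\dots+\rho_\ell$.

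*Step 1: The charge fluctuations are bounded.* The interaction commutes with $N_\ell$, and so do all hopping terms except those that cross an end of the interval. Since $\omega$ is a ground state and $1-e^{-\tau E}\le\tau E$,

$$\omega(N_\ell^2)-\omega\big(N_\ell(\tau)N_\ell\big)\le\frac\tau2\,\omega\big([N_\ell,[H,N_\ell]]\big)\le{\rm const}\,\tau,$$

uniformly in $\ell$. Furthermore $\omega(N_\ell(\tau)N_\ell)\le\frac\ell4B(\tau)$. Divide by $\ell$ and let $\ell\to\infty$ to get
$$0\le\sum_xC(x)\le\tfrac14B(\tau)\qquad\text{for all }\tau>0.$$
As $B$ is integrable, $\sum_xC(x)=0$. By (VII.1),

$$\omega(N_\ell^2)=-\sum_x\min\{|x|,\ell\}\,C(x)\le\sum_x|x|\,|C(x)|<\infty.$$

*Step 2: The process has a component of period two.* This is the argument of Aizenman, Goldstein and Lebowitz [AGL], a relative of the Lieb–Schultz–Mattis theorem [LSM]. By Step 1, the averages $\frac1\ell\sum_{j\le\ell}N_j$ have a real weak limit point $\varphi$ in $L^2$. We have $N_j-N_j\circ S=\rho_1-\rho_{j+1}$, and the averages of $\rho_{j+1}$ tend to zero. Hence $\varphi-\varphi\circ S=\rho_1$.

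Since $\rho_1=\pm\frac12$, the function $\Psi=e^{2\pi i\varphi}$ obeys $\Psi\circ S=-\Psi$. Thus

$$\mathbb E\,\Psi=0,\qquad\mathbb E\big[\bar\Psi\cdot\Psi\circ S^\ell\big]=(-1)^\ell.\tag{VII.2}$$

*Step 3: The process is mixing.* Fix finite sets $A,A'\subset\mathbb Z$, and consider the joint law of $(X_{x,0})_{x\in A}$ and $(X_{x+\ell,0})_{x\in A'}$. By Proposition VI.2, each of its limit points as $\ell\to\infty$ is a Lee–Yang measure. By (VII.1), the covariances between the two families vanish in the limit. By Proposition VI.3, each limit point is a product measure.

The variables $X_{x,0}$ and $2\rho_x$ differ only by deterministic signs. Therefore

$$\mathbb E\big[f\cdot g\circ S^\ell\big]\longrightarrow\mathbb E f\ \mathbb E g$$

for all local functions $f,g$ of the process, and by density for all $f,g\in L^2$. This contradicts (VII.2). ∎

## Appendix A: Order Along the Chains

**Proof of Corollary II.7:** The Hamiltonian (I.1) is a density stack with $d=1$, $r=D-1$, $t(\pm1)=-1$, $v(\pm1)=V/2$ and $J=rV$. By Theorem II.6.i, $m(\omega)\ge m_0$ for $\beta\ge\beta_0$. It remains to show that $\omega(X_uX_0)\to m(\omega)^2$ as $|u|\to\infty$.

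For $L\equiv2\bmod4$ we can also reflect in planes that cut the chains, as in [MN]. Up to a constant, the interaction is $\frac V8\sum_{\langle uu'\rangle}(X_u-X_{u'})^2$. Define $Z(f)$ by replacing $X$ by $X-f$ on all bonds.

For $1\le x\le L/2$ set $b_{x,z}=(-1)^{x+1}c^*_{1-x,z}$. The hopping term in the other half of the torus is then the same polynomial in the $b$'s as the hopping term in $1\le x\le L/2$ is in the $c$'s. Also
$$X_{1-x,z}=(-1)^{x+|z|}(2b^*_{x,z}b_{x,z}-1).$$
Because $L/2$ is odd, the hopping terms that cross the two planes add up to
$$-\sum_z\sum_{x\in\{1,L/2\}}\big(b_{x,z}c_{x,z}+c^*_{x,z}b^*_{x,z}\big).$$
By Lemmas III.1 and III.2, $Z(f)^2\le Z(f^+)Z(f^-)$ holds for these reflections too.

The proof of Proposition III.4 now applies in all $D$ directions. With $\hat X_q=L^{-D/2}\sum_ue^{iq\cdot u}X_u$, it gives

$$b(q):=\int_0^\beta\langle\hat X_q^*(\tau)\hat X_q\rangle\,d\tau\le\frac2{V\sum_{i=1}^D(1-\cos q_i)},\qquad q\ne0.$$

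The double commutator $c(q)=\langle[\hat X_q^*,[H,\hat X_q]]\rangle$ is bounded uniformly in $q$ and $L$. The Falk–Bruch inequality [DLS, §3] gives
$$\langle\hat X_q^*\hat X_q\rangle\le\frac{b(q)}\beta+\frac12\sqrt{b(q)\,c(q)}.$$

Hence $\omega(X_uX_0)$ is the Fourier transform of a probability measure that is absolutely continuous away from $q=0$. By the Riemann–Lebesgue lemma, $\omega(X_uX_0)$ converges to the mass of the atom at zero. Averaging over $u=(0,z)$ identifies this limit with $m(\omega)^2$. ∎

## Notation

| Symbol | Description | Reference |
|---|---|---|
| $d$, $r$ | dimension of a layer, number of stacking directions | beginning of §II |
| $J$ | interlayer coupling constant | beginning of §II |
| $p$, $W$ | interlayer coupling and its Green function at the origin | Definition II.1 |
| $\rho_{x,z}$ | centered density | Definition II.2 |
| $\Delta_{x,z}$ | pair annihilation operator | Definition II.3 |
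| $X_{x,z}$ | order field | Definitions II.2, II.3 |
| $\langle\,\cdot\,\rangle$, $\omega$ | Gibbs state on the torus, infinite volume state | Definition II.4 |
| $m(\omega)$ | order parameter | Definition II.4.ii |
| $A(\tau)$ | imaginary time evolution | Remark II.5 |
| $G^\pm$, $\gamma$, $n(\mathbf k)$ | exact propagator, its equal time value, occupation number | before Theorem II.8 |
| $\chi(x,\tau)$ | correlation of the order field within one layer | before Proposition III.5 |
| const | constant that may depend on the Hamiltonian, but not on the state or the volume | |
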